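\documentclass[11pt]{article}
\usepackage{fullpage, times, amsmath, amssymb}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\dist}{\mathrm{d}}
\newcommand{\ket}[1]{| #1 \rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bone}{\mathbf{1}}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{result}{Result}
\newtheorem{fact}{Fact}
\newtheorem{lemma}{Lemma}
\newcommand{\qed}{\hfill{$\rule{6pt}{6pt}$}}
\newenvironment{proof}{\noindent{\bf Proof:}}{\qed\medskip}

\title{Lower bounds for triangle detection in the quantum CONGEST model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a basic problem of distributed computing, {\em triangle detection}:
the $n$ processors of a network must decide whether the network contains a
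triangle, using messages of size $O(\log n)$. Assadi and Sundaresan recently
showed that classical algorithms need $\Omega(\log\log n)$ rounds. For
algorithms with quantum messages, to our knowledge, not even a constant number
of rounds had been ruled out.

We prove that quantum algorithms need $\Omega(\sqrt{\log n/\log\log n}\,)$
rounds. The bound holds on planar networks, where $O(\log n)$ rounds suffice.
It extends to every fixed subgraph containing a cycle. Hence a connected
subgraph can be detected in a constant number of quantum rounds if and only if
it is a tree.

The proof builds on the information-theoretic round elimination of Sen and
Venkatesh. Using a conditional form of the average encoding theorem, we show
that a vertex of high degree can serve a few of its edges on separate clocks,
finishing all rounds on one edge before it starts on another. It follows that
a triangle planted in a regular tree goes unnoticed.
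\end{abstract}

\section{Introduction}

\subsection{The problem and the model}
In the CONGEST model a graph is both the input and the communication network.
Computation is free, and the only restriction is on the length of the
messages. We work with the usual quantum version of the model.

\begin{definition}[The quantum CONGEST model]
The network is a connected graph on $n$ vertices with distinct identifiers
from $\{1,\ldots,N\}$, where $n \le N \le n^{O(1)}$. A vertex knows $n$, its
own identifier, and the identifier of the neighbour behind each of its
numbered ports. The vertices share a random string but no prior entanglement.
In each round every vertex performs an arbitrary quantum operation on its
finite-dimensional registers and sends $B$ qubits along each incident edge. We
call $B$ the {\em bandwidth}. The standard choice is $B=O(\log n)$.
\end{definition}

\begin{definition}[Subgraph detection]
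An algorithm {\em detects} a graph $H$ if at the end every vertex accepts or
rejects, and the following holds. If the network has no subgraph isomorphic to
$H$, then with probability at least $2/3$ all vertices accept. Otherwise, with
probability at least $2/3$ some vertex rejects.
\end{definition}

With unbounded messages a triangle is detected in one round. A lower bound
must therefore exploit congestion, and cannot rest on distances alone.

\subsection{Previous work}
Izumi and Le Gall~\cite{IL} gave the first sublinear classical algorithm for
triangle detection, and the best classical bound is now $\tilde O(n^{1/3})$
rounds~\cite{CPSZ}. The known quantum algorithms are faster. Izumi, Le Gall
and Magniez~\cite{ILM} achieved $\tilde O(n^{1/4})$ rounds, and Censor-Hillel,
Fischer, Le Gall, Leitersdorf and Oshman~\cite{CFLLO} achieved
$\tilde O(n^{1/5})$. On networks of bounded degeneracy, which include planar
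networks, Korhonen and Rybicki~\cite{KR} detect triangles deterministically in
$O(\log n)$ rounds.

Lower bounds are a long-standing problem; see the survey~\cite{CH}. Reductions
from two-party communication give polynomial bounds for longer cycles, also
against quantum algorithms~\cite{FLMT}. They fail for triangles, because one
side of any cut holds two vertices of the triangle and so sees all three
edges. Abboud, Censor-Hillel, Khoury and Lenzen~\cite{ACKL} excluded one-round
deterministic algorithms, and Fischer, Gonen, Kuhn and Oshman~\cite{FGKO}
excluded one-round randomised algorithms. Eden et al.~\cite{EFFKO} showed that
a bound of $n^{\Omega(1)}$ rounds would imply new circuit lower bounds. The
work closest to ours is that of Assadi and Sundaresan~\cite{AS}, who used
round elimination to prove a randomised lower bound of $\Omega(\log\log n)$
rounds. They regard their technique as tailored to doubly logarithmic bounds,
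and propose $\Omega(\log n)$ as the realistic target.

All of these lower bounds for triangles are classical, and it is not safe to
assume that they carry over. Colouring a cycle with three colours takes
$\Theta(\log^* n)$ classical rounds, yet Flin, Li and Suomela~\cite{FLS}
recently solved it in a constant number of quantum rounds. A form of quantum
round elimination is known for colouring rooted trees~\cite{FMZ}, but it
concerns unbounded messages and so says nothing about triangles. This leaves
the following question. Can a quantum network detect a triangle in a constant
number of rounds, or in $(\log\log n)^{O(1)}$ rounds?

\subsection{Our results}
We show that it cannot.

\subsubsection{The triangle detection problem}
\begin{result}
If a quantum algorithm with $r \ge 1$ rounds and bandwidth $B$ detects
triangles, then
\[
\log n = O\bigl(r\,\log(2r)\,(r+\log(B+\log n))\bigr).
\]
In particular,
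\begin{enumerate}
\item[(a)] $r=\Omega(\sqrt{\log n/\log\log n}\,)$ whenever
$B\le 2^{\sqrt{\log n/\log\log n}}$;
\item[(b)] for fixed $r$ and large $n$, $B\ge n^{\Omega(1/(r\log 2r))}$.
\end{enumerate}
This holds even if the network is promised to be a tree, or a tree with one
more edge that closes a triangle.
\end{result}

The bound in (a) is exponentially larger than the classical bound
of~\cite{AS}. Together with~\cite{KR}, it shows that the quantum round
complexity on planar networks is $(\log n)^{\Theta(1)}$, with exponent between
$1/2-o(1)$ and $1$. We do not determine this exponent, and we do not reach the
$\Omega(\log n)$ target of~\cite{AS}.

\subsubsection{An elimination lemma for the edges at a vertex}
Round elimination usually removes the first message of a protocol. Our lemma
removes, for all rounds at once, the dependence of the messages on one edge
upon the messages arriving on a few other edges. We state it informally here
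and precisely as Lemma~\ref{lem:clocks}.

\begin{result}
Run an $r$-round quantum algorithm with $\beta$-qubit messages on a deep
$\Delta$-regular tree, and single out a constant number of edges at the root.
Suppose $\Delta\ge(2r\beta/\eta)^{c\log 2r}$ for a suitable constant $c$. Then
the root, with its remaining subtrees, can be replaced by a device that plays
the rounds on the chosen edges one at a time, in any interleaving. Each step
adds an error of at most $\eta$. Whenever all chosen edges have played $t$
rounds, the state is that of the original algorithm after $t$ rounds, up to
the accumulated error.
\end{result}

\subsubsection{Applications to other problems}
The lemma hides a clique of any fixed size. This decides which connected
subgraphs can be detected in a constant number of quantum rounds.

\begin{result}
Let $H$ be a fixed connected graph and let $B=\Theta(\log n)$. If $H$ is a
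tree, it can be detected in $O(1)$ rounds. Otherwise every quantum algorithm
detecting $H$ needs $\Omega(\sqrt{\log n/\log\log n}\,)$ rounds.
\end{result}

The upper bound for trees is classical and known~\cite{Even,KR}.

\subsection{Our techniques}
We start from the proof that Sen and Venkatesh~\cite{SV} gave for their
strengthening of the round elimination lemma of~\cite{MNSW}. By the chain
rule, a short message says little about a random one of many inputs, even
given the inputs that precede it. The average encoding theorem of Klauck,
Nayak, Ta-Shma and Zuckerman~\cite{KNTZ} then lets the sender produce the
message without that input, and a local unitary repairs the sender's state.
For us the many inputs are the $\Delta$ subtrees at a vertex, and the short
message is everything that crosses one edge during the whole run.

These inputs are quantum, and they are correlated through their common
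neighbour. Classically one can condition on a few of them to make the others
nearly independent, as in~\cite{RT}. This has no direct quantum analogue. The
antisymmetric state is invariant under permutations, but its two-party
marginal is far from every mixture of product states~\cite{CKMR}, and our
registers have dimension large enough for this to occur. We use instead the
recovery maps of Fawzi and Renner~\cite{FR}, which give a conditional average
encoding theorem. The chain rule is applied to extendible states in a similar
way by Brand\~ao and Harrow~\cite{BH}, and Li and Winter~\cite{LW} use
recovery maps to build extensions of a state.

With this tool we construct one joint state of subtrees that have been stopped
at {\em different} times. No such state occurs in the algorithm. We glue it
together from states that do occur, along a balanced binary tree of time
intervals. Local unitaries between purifications of its marginals then give
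the device of Result~2. This last step resembles the theorem that semicausal
operations are semilocalisable~\cite{ESW}.

Finally we install the device at the three corners of a triangle. If the edge
opposite a corner is played last, that corner sees an ordinary tree. It
remains to show that the order of play hardly matters. We do so by a hybrid
argument with local transitions, in the spirit of Jain, Radhakrishnan and
Sen~\cite{JRS}. The device is only guaranteed to work on states that arise in
a tree, so the argument must establish along the way that it meets such
states. This costs a factor $2^{O(r)}$ in the error, which is the source of
the square root in our bound.

\subsection{Organisation of the paper}
Section~\ref{sec:prelim} fixes notation and collects the facts we use.
Section~\ref{sec:glue} proves two intermediate results on symmetric states,
and Section~\ref{sec:clocks} derives the elimination lemma from them.
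Section~\ref{sec:hide} shows that a planted clique goes unnoticed. The lower
bounds for triangles and for other subgraphs follow in
Sections~\ref{sec:triangle} and~\ref{sec:other}, and
Section~\ref{sec:conclusion} lists open problems. The appendix proves the
conditional average encoding theorem.

\section{Preliminaries}
\label{sec:prelim}
Logarithms are to base $2$ and all Hilbert spaces are finite dimensional. We
fix an integer $h\ge3$ and put $k=h-1$. For triangles, $h=3$ and $k=2$.
Constants may depend on $h$.

\subsection{Quantum CONGEST algorithms}
\label{subsec:normal}
Fix an algorithm and a value of its shared random string. We put it into a
normal form. Add a first round in which every vertex sends its identifier to
its neighbours, so that no initial knowledge of them is needed. In
Sections~\ref{sec:prelim}--\ref{sec:hide}, $r$ is the number of rounds
including this one, and every message has
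$\beta=\max\{B,\lceil\log N\rceil\}$ qubits.

Each vertex has a memory, and a {\em port register} of $\beta$ qubits for each
incident edge. In a round, every vertex applies a unitary to its registers,
and then the two port registers of every edge are swapped. All measurements
are deferred to the end.

We let each vertex independently choose a uniformly random identifier and a
uniformly random numbering of its ports. If identifiers collide, the unitaries
are defined arbitrarily. The vertex makes these choices as part of its first
unitary, by preparing a uniform superposition in a memory register that is
afterwards used only as a control. Thus all registers start in $\ket{0}$, the
global state is pure, and the unitaries of a vertex depend only on its degree
and on the round. The resulting circuit can be run on a graph of any size.

The next fact follows by cancelling the gates outside the backward light cone.
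It also holds for fixed identifiers and port numberings.

\begin{fact}[Light cones]
\label{fact:cone}
The joint state of some registers after $t$ rounds is unaffected by changes to
the network that involve only vertices at distance more than $t$ from the
owners of these registers. Sets of vertices at pairwise distance more than
$2r$ have independent outputs.
\end{fact}

\subsection{Trees and planted cliques}
Let $\Delta\ge h$. A {\em branch} is the complete rooted tree of depth $2r$ in
which every inner vertex has $\Delta-1$ children, together with one dangling
edge at its root. We write $F$ for all registers of a branch, including the
port register of the dangling edge. Let $U_t$ be the unitary on $F$ that
performs round $t$ except for the swap on the dangling edge.

A {\em part} consists of a vertex, its {\em centre}, with $\Delta-k$ branches
attached and with $k$ dangling edges. The port registers of the dangling edges
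are $M_1,\ldots,M_k$. Let $W_t$ be the unitary on the registers of a part that
performs round $t$ except for the swaps on the dangling edges.

\begin{definition}[The two networks]
The tree $T$ is a part with a branch attached to each dangling edge. The
network $T^*$ consists of $h$ parts whose dangling edges are joined in pairs
so that the centres form a clique.
\end{definition}

The centre of $T$ has $\Delta$ branches. Let $F_i$ denote the registers of the
$i$th branch, let $M_i$ be the centre's port register facing it, and put
$G_i=M_iF_i$. Let $\Gamma_t$ be the unitary on $G=MF$ that applies $U_t$ and
then swaps $M$ with the port register of the dangling edge. We write
$\Gamma^{(i)}_t$ for its copy on $G_i$. Round $t$ of $T$ is the unitary of the
centre followed by $\Gamma_t^{\otimes\Delta}$.

Let $\rho_t$ and $\sigma_t$ be the states of $G_1\cdots G_\Delta$ and
$F_1\cdots F_\Delta$ after $t$ rounds on $T$. Their marginals on $j$ branches
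are $\rho_t^{(j)}$ and $\sigma_t^{(j)}$. Define channels from $G$ to $F$ by
\[
\Lambda(\xi)=\Tr_M\,\xi, \qquad
\Lambda_t(\xi)=\Tr_M\,(\Gamma_t^\dagger\,\xi\,\Gamma_t),
\]
and put $C=(2r+1)\beta$.

\begin{fact}
\label{fact:tree}
For $0\le t\le r$ the following hold.
\begin{enumerate}
\item[(a)] $\rho_t$ and $\sigma_t$ are invariant under permutations of the
branches.
\item[(b)] $\rho^{(1)}_t$ and $\sigma^{(1)}_t$ have rank at most $2^C$.
\item[(c)] $\Lambda^{\otimes\Delta}(\rho_t)=\sigma_t$, and
$\Lambda_{t+1}^{\otimes\Delta}(\rho_{t+1})=\sigma_t$ if $t<r$.
\item[(d)] Join two branches by their dangling edges, and let $\chi_t$ be the
state after $t$ rounds. Its marginal on the second branch together with the
first branch's port register for the joining edge is $\rho^{(1)}_t$.
\end{enumerate}
\end{fact}
\begin{proof}
Part (a) holds because the branches are identical and the centre numbers its
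ports at random. For (b), each round multiplies the Schmidt rank between a
branch and the rest by at most $4^\beta$, and $M$ contributes a further factor
$2^\beta$. Part (c) holds because the unitary of the centre does not act on
$F_1\cdots F_\Delta$. For (d), view the root of the first branch as the centre
of $T$. The two networks then differ only at distance $2r>t$ or more from it,
on the side away from the second branch, so Fact~\ref{fact:cone} applies.
\end{proof}

\subsection{Some quantum information theoretic facts}
We refer to~\cite{NC} for background. The fidelity of two states is
$\mathsf{F}(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$, and their {\em Bures
distance} is $\dist(\rho,\sigma)=\sqrt{2-2\mathsf{F}(\rho,\sigma)}$. This is a
metric that does not increase under channels. It bounds the difference between
the probabilities of any measurement outcome. When we say that a state is
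within $\epsilon$ of another, we mean Bures distance for density matrices and
Euclidean distance for vectors. Subscripts naming registers denote marginals.

\begin{fact}[Local transition; Uhlmann's theorem]
\label{fact:uhlmann}
For unit vectors $\psi,\phi\in\cK\otimes\cH$, the minimum of $\|V\psi-\phi\|$
over unitaries $V$ on $\cK$ equals $\dist(\psi_\cH,\phi_\cH)$.
\end{fact}

We will also use the following consequence. If $D$ is an operator on $\cH$
with $\|D\|\le2$, then
\begin{equation}
\label{eq:transfer}
\|D\psi\|\le\|D\phi\|+2\,\dist(\psi_\cH,\phi_\cH).
\end{equation}
Indeed, $\|D\psi\|=\|DV\psi\|$ for the unitary $V$ above. Here $\psi$ and
$\phi$ may have different purifying spaces, since both embed in a common one.

\begin{fact}[Fawzi and Renner~\cite{FR}]
\label{fact:FR}
For every state $\rho_{XPY}$ there is a channel $\mathcal R$ from $P$ to $XP$
such that
$\mathsf{F}(\rho_{XPY},\mathcal R(\rho_{PY}))\ge2^{-I(X:Y\mid P)/2}$.
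\end{fact}

\begin{fact}[Conditional average encoding]
\label{fact:avg}
Let $\rho$ be a state of $XY_1\cdots Y_J$ that is invariant under permutations
of $Y_1,\ldots,Y_J$, and let $\dim X\le2^\ell$. Then there is a channel $\cN$
from $Y_1\cdots Y_{J-1}$ to $X$ such that
\[
\dist\bigl(\rho_{XY_J},\,\cN(\rho_{Y_1\cdots Y_J})\bigr)\le\sqrt{2\ell/J}.
\]
\end{fact}

In words, a short register $X$ can be produced without touching $Y_J$, and
still be correctly correlated with it. The proof is in the appendix.

\section{Gluing symmetric states}
\label{sec:glue}
We consider registers of several {\em types}, where all registers of one type
have the same Hilbert space. A state is {\em symmetric} if it is invariant
under permutations of the registers within each type.

The first lemma says that if two families of registers are interchangeable
with each other, then they remain so in the presence of any short register.

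\begin{lemma}[Substitution]
\label{lem:subst}
Let $\Omega$ be a state of $XY_1\cdots Y_JZ_1\cdots Z_J$ that is invariant
under permutations of the $Y_i$ and under permutations of the $Z_i$, and let
$\dim X\le2^\ell$. Suppose its marginal on $Y_1\cdots Y_JZ_1\cdots Z_J$ is
within $\epsilon$ of a state invariant under all permutations of these $2J$
registers. Then
\[
\dist(\Omega_{XY_J},\Omega_{XZ_J})\le2\epsilon+2\sqrt{2\ell/J}.
\]
\end{lemma}
\begin{proof}
Apply Fact~\ref{fact:avg} to the $J$ pairs $Y_iZ_i$, and let $P$ denote the
first $J-1$ pairs. We obtain one channel $\cN$ from $P$ to $X$ such that
$\Omega_{XY_J}$ is within $\sqrt{2\ell/J}$ of $\cN(\Omega_{PY_J})$, and
$\Omega_{XZ_J}$ is within $\sqrt{2\ell/J}$ of $\cN(\Omega_{PZ_J})$. By
hypothesis, $\Omega_{PY_J}$ and $\Omega_{PZ_J}$ are both within $\epsilon$ of
the same state. The triangle inequality finishes the proof.
\end{proof}

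The second lemma joins a sequence of states in which consecutive states share
a marginal. This is impossible for quantum states in general. It becomes
approximately possible when every type comes in many symmetric copies and we
keep only a few of them.

\begin{lemma}[Gluing]
\label{lem:glue}
Consider types $0,\ldots,L$, each of dimension at most $2^C$, where
$L,C\ge1$. Let $m\ge1$ be an integer, let $0<\epsilon<1$, and put
\[
g=\lceil12\,mL^5C/\epsilon^2\rceil,\qquad K=m\,g^{\lceil\log L\rceil}.
\]
For $0\le p<L$, let $\theta_p$ be a symmetric state of $K$ registers of type
$p$ and $K$ registers of type $p+1$. Suppose that $\theta_{p-1}$ and
$\theta_p$ have the same marginal on type $p$ for $0<p<L$. Then there is a
symmetric state $\Omega$, with $m$ registers of each type, whose marginal on
types $p$ and $p+1$ is within $\epsilon$ of the corresponding marginal of
$\theta_p$ for every $p<L$.
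\end{lemma}
\begin{proof}
Let $\nu_p$ be the marginal on type $p$ prescribed by the $\theta$'s. For an
interval of types and $m\le K'\le K$, call a symmetric state with $K'$
registers of each type in the interval a {\em $(K',\alpha)$-chain} if
\begin{enumerate}
\item[(i)] its marginal on each type $p$ is within $\alpha$ of the marginal of
$\nu_p$ on $K'$ registers;
\item[(ii)] its marginal on $m$ registers of type $p$ and $m$ of type $p+1$ is
within $\alpha$ of the corresponding marginal of $\theta_p$, whenever both
types are in the interval.
\end{enumerate}
Each $\theta_p$ is a $(K,0)$-chain on $[p,p+1]$. Put $\delta=\epsilon/(2L^2)$,
so that $g\ge3mLC/\delta^2$. We claim that $(gK',\alpha)$-chains $\Omega'$ on
$[a,p]$ and $\Omega''$ on $[p,b]$, where $K'\ge m$, yield a
$(K',3\alpha+\delta)$-chain on $[a,b]$.

In $\Omega''$, let $X$ consist of $K'$ registers of each of the types
$p+1,\ldots,b$. Then $\log\dim X\le K'LC$. Put
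$J=\lceil2K'LC/\delta^2\rceil$ and note that $(J-1)m+K'\le gK'$. Choose $J$
disjoint blocks of $m$ registers of type $p$. Call the first $J-1$ blocks $P$
and the last one $Q$. Fact~\ref{fact:avg} gives a channel $\cN$ from $P$ to
$X$ with
\[
\dist\bigl(\Omega''_{XQ},\,\cN(\Omega''_{PQ})\bigr)\le\delta.
\]
We may assume that $\cN$ ends by permuting the registers of each type in $X$
at random, since $\Omega''_{XQ}$ is invariant under this operation.

Now apply $\cN$ to $(J-1)m$ registers of type $p$ in $\Omega'$, again called
$P$. Keep the output $X$, and keep $K'$ registers of each of the types
$a,\ldots,p$, taking those of type $p$ outside $P$. The resulting state
$\Omega$ is symmetric. Conditions (i) and (ii) for types in $[a,p]$ are
inherited from $\Omega'$. Let $Q$ be any $m$ of the kept registers of type
$p$. By (i) for both chains, $\dist(\Omega'_{PQ},\Omega''_{PQ})\le2\alpha$.
Hence
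\[
\dist(\Omega_{XQ},\Omega''_{XQ})
=\dist\bigl(\cN(\Omega'_{PQ}),\,\Omega''_{XQ}\bigr)\le2\alpha+\delta.
\]
All remaining conditions concern marginals of $XQ$, and $\Omega''$ satisfies
them with error $\alpha$. This proves the claim.

By induction on $q\le\lceil\log L\rceil$, every interval $[a,b]$ with
$1\le b-a\le2^q$ has a $(K/g^q,\,(3^q-1)\delta/2)$-chain. In the inductive
step we use a marginal of $\theta_a$ if $b-a=1$, and otherwise we split the
interval in the middle and apply the claim. For $q=\lceil\log L\rceil$ we have
$K/g^q=m$ and $3^q\delta/2\le2L^2\delta=\epsilon$.
\end{proof}

\section{The elimination lemma}
\label{sec:clocks}
Fix a register $\cA$ large enough for three purposes. It can hold all
registers of a part other than $M_1,\ldots,M_k$. It can hold all registers of
a branch other than the port register of the dangling edge. And it can purify
any state of $G_1\cdots G_k$. Fix embeddings for the first two purposes, both
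taking the initial state to $\ket0$. Extending by the identity, we regard
$W_t$ as a unitary on $\cA M_1\cdots M_k$, and $U_t$ as a unitary on $\cA M_i$
for any $i$.

A vector $\bt\in\{0,\ldots,r\}^k$ records how many rounds have been played on
each of the $k$ edges. We write $\be_i$ for the $i$th unit vector and $\bone$
for the all-ones vector.

\begin{lemma}[Elimination lemma]
\label{lem:clocks}
There is a constant $c_1$ with the following property. Let $0<\eta<1$ and
$\Delta\ge(2r\beta/\eta)^{c_1\log2r}$. Then there are unit vectors
$\Theta(\bt)$ on $\cA G_1\cdots G_k$, and unitaries $V_i(\bt)$ on $\cA M_i$
defined whenever $t_i<r$, such that
\begin{enumerate}
\item[(a)]
$\bigl\|\Gamma^{(i)}_{t_i+1}V_i(\bt)\,\Theta(\bt)-\Theta(\bt+\be_i)\bigr\|
\le\eta$;
\item[(b)] $\Theta(t\bone)$ is the state of $T$ after $t$ rounds;
\item[(c)] $V_i(t\be_i)=U_{t+1}$.
\end{enumerate}
\end{lemma}

By (a), the device can play one round on edge $i$ without touching the other
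port registers. By (c), as long as only one edge has been played, the device
behaves exactly like a branch.

\medskip
\begin{proof}
The argument has three stages. We outline them and then fill in the details.

\paragraph{Idea of Stage 1:} The states $\rho_t$ and $\rho_{t+1}$ have the
common image $\sigma_t$. We glue along these images to get one state that
contains branches stopped at every possible time.

\paragraph{Idea of Stage 2:} In the glued state, a branch stopped at time $t$
and a branch stopped at time $t+1$ can both be turned into a copy of $F$ at
time $t$. By substitution, the other $k-1$ branches cannot tell the two apart.

\paragraph{Idea of Stage 3:} We purify the marginals on $k$ branches and pass
from one purification to the next by local transitions.

\paragraph{Stage 1:}
For $0\le t\le r$, let type $2t$ be the support of $\rho_t^{(1)}$. For
$0\le t<r$, let type $2t+1$ be the support of $\sigma_t^{(1)}$. By
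Fact~\ref{fact:tree}(b) these spaces have dimension at most $2^C$. Put
\[
L=2r,\qquad\epsilon=\eta/12,\qquad J=\lceil128\,kC/\eta^2\rceil,\qquad m=J+k,
\]
and let $g$ and $K$ be as in Lemma~\ref{lem:glue}. Both $m$ and $g$ are
bounded by a fixed power of $2r\beta/\eta$. So $\Delta\ge2K$ if $c_1$ is large
enough.

Obtain $\theta_{2t}$ from $\rho_t^{(2K)}$ by applying $\Lambda$ to $K$ of the
registers. Obtain $\theta_{2t+1}$ from $\rho_{t+1}^{(2K)}$ by applying
$\Lambda_{t+1}$ to $K$ of the registers. By Fact~\ref{fact:tree}(a) and (c),
these states are symmetric, and their marginals on types $2t$ and $2t+1$ are
always $\rho_t^{(K)}$ and $\sigma_t^{(K)}$. In particular they are supported
on the right spaces. Let $\Omega$ be the state given by Lemma~\ref{lem:glue}.

\paragraph{Stage 2:}
Let $\omega(\bt)$ be the marginal of $\Omega$ on $k$ distinct registers of
types $2t_1,\ldots,2t_k$, viewed as a state of $G_1\cdots G_k$. By symmetry,
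the choice of registers does not matter.

Fix $\bt$ and $i$ with $t=t_i<r$. Let $X$ consist of $k-1$ distinct registers
of the types $2t_j$, $j\ne i$. Let $Z_1,\ldots,Z_J$ be registers of type
$2t+1$. Obtain $Y_1,\ldots,Y_J$ by applying $\Lambda$ to $J$ registers of type
$2t$ outside $X$. The marginal on the $Y$'s and $Z$'s is within $\epsilon$ of
$\sigma_t^{(2J)}$, which is invariant under all permutations. Write
$\Lambda^{(i)}$ for $\Lambda$ acting on $G_i$. Lemma~\ref{lem:subst} with
$\ell=kC$ gives
\[
\dist\bigl(\Lambda^{(i)}(\omega(\bt)),\,\Omega_{XZ_J}\bigr)
\le2\epsilon+\eta/4.
\]
The same argument, with $\Lambda_{t+1}$ applied to $J$ registers of type
$2t+2$ outside $X$, gives the same bound for
$\Lambda^{(i)}_{t+1}(\omega(\bt+\be_i))$. Therefore
\begin{equation}
\label{eq:consistent}
\dist\bigl(\Lambda^{(i)}(\omega(\bt)),\,
\Lambda^{(i)}_{t_i+1}(\omega(\bt+\be_i))\bigr)\le4\epsilon+\eta/2.
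\end{equation}

\paragraph{Stage 3:}
We define $\Theta(\bt)$ in three cases.
\begin{itemize}
\item If $\bt=t\bone$, it is the state of $T$ after $t$ rounds. Its marginal
on $G_1\cdots G_k$ is $\rho_t^{(k)}$.
\item If $\bt=t\be_i$, it is the state $\chi_t$ of Fact~\ref{fact:tree}(d),
with the first branch in $\cA M_i$ and the second in $F_i$, and with $\ket0$
in $G_j$ for $j\ne i$. Its marginal on $G_i$ is $\rho_t^{(1)}$.
\item Otherwise it is any purification of $\omega(\bt)$.
\end{itemize}
Since $k\ge2$, the first two cases overlap only at $\bt=0$, where both give
the all-zero state. In every case the marginal of $\Theta(\bt)$ on
$G_1\cdots G_k$ is within $\epsilon$ of $\omega(\bt)$. For the second case,
note that type $0$ is spanned by $\ket0$. So when the $\omega$'s are replaced
by these marginals, (\ref{eq:consistent}) holds with the bound
$6\epsilon+\eta/2=\eta$.

By the definition of the two channels, this says that the vectors
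$\Theta(\bt)$ and $(\Gamma^{(i)}_{t_i+1})^\dagger\,\Theta(\bt+\be_i)$ have
marginals within $\eta$ of each other on the registers outside $\cA M_i$.
Fact~\ref{fact:uhlmann} now gives a unitary $V_i(\bt)$ on $\cA M_i$ satisfying
(a). If $\bt=t\be_i$ we take $V_i(\bt)=U_{t+1}$ instead, and (a) holds with no
error by the definition of $\chi_t$. Properties (b) and (c) hold by
construction.
\end{proof}

\section{Hiding a clique in a tree}
\label{sec:hide}

\begin{lemma}
\label{lem:hide}
For every $0<\epsilon<1$ there is a constant $c_2$ with the following
property. If $\Delta\ge(2^r\beta)^{c_2\log2r}$, then after $r$ rounds the
state of each part in $T^*$ is within $\epsilon$ of the state of the part in
$T$.
\end{lemma}
\begin{proof}
Put $\eta=\epsilon/(8hkr^2\,2^{hkr})$. If $c_2$ is large enough,
Lemma~\ref{lem:clocks} applies. Let $P=\cA M_1\cdots M_k$, and let $\mu(\bt)$
be the marginal of $\Theta(\bt)$ on $P$.

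Give each vertex $v$ of the clique its own copy $P_v$ of $P$, and give each
edge of the clique a clock, initially $0$. Let $\bt_v$ list the clocks of the
edges at the $k$ ports of $v$. Suppose the edge $uv$ is at port $i$ of $u$ and
at port $j$ of $v$. To {\em advance} it, we apply $V_i(\bt_u)$ to $P_u$ and
$V_j(\bt_v)$ to $P_v$, swap the two port registers of the edge, and add one to
its clock. A {\em schedule} is a sequence of edges in which each edge occurs
at most $r$ times. Let $\Psi_s$ be the vector obtained from the all-zero state
by advancing the edges of a schedule $s$ in order. Two schedules are
{\em equivalent} if they end with the same clocks.

\paragraph{Idea of Stage 1:} If the edges at $v$ are advanced first, then $v$
sees a tree.

\paragraph{Idea of Stage 2:} Two advances almost commute when their common
vertex has almost the state it would have in a tree. By induction on the
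length, equivalent schedules give almost the same vector.

\paragraph{Idea of Stage 3:} Advancing every edge once is almost the same as
playing one round of the algorithm on $T^*$.

\paragraph{Stage 1:}
Suppose that in $s$ all edges at $v$ come before all other edges. During this
first phase, every other vertex $u$ has all its clocks at $0$ except that of
$uv$. By Lemma~\ref{lem:clocks}(c), $u$ acts exactly as a branch, and its
other port registers stay in $\ket0$. So advancing the edge at port $i$ of $v$
applies $\Gamma^{(i)}_{t_i+1}V_i(\bt)$, where $\bt$ is the current value of
$\bt_v$. There are at most $kr$ such advances. By Lemma~\ref{lem:clocks}(a),
the state at the end of the phase is within $kr\eta$ of $\Theta(\bt_v)$,
tensored with the idle registers. Later advances change neither the marginal
on $P_v$ nor $\bt_v$. Hence
\begin{equation}
\label{eq:star}
\dist\bigl((\Psi_s)_{P_v},\,\mu(\bt_v)\bigr)\le kr\eta.
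\end{equation}

\paragraph{Stage 2:}
Let $\lambda_q$ be the maximum of $\|\Psi_s-\Psi_{s'}\|$ over equivalent
schedules of length at most $q$. Then $\lambda_0=\lambda_1=0$. Every schedule
is equivalent to one in which the edges at $v$ come first. So by
(\ref{eq:star}), for every schedule $s$ of length at most $q$ and every $v$,
\begin{equation}
\label{eq:marginal}
\dist\bigl((\Psi_s)_{P_v},\,\mu(\bt_v)\bigr)\le\lambda_q+kr\eta.
\end{equation}

For distinct ports $i,j$ with $t_i,t_j<r$, define an operator on $P$ by
\[
D_{ij}(\bt)=V_j(\bt+\be_i)V_i(\bt)-V_i(\bt+\be_j)V_j(\bt).
\]
It has norm at most $2$. Each $V_i$ commutes with $\Gamma^{(j)}$, and each
$V_j$ with $\Gamma^{(i)}$, because they act on disjoint registers. So by
Lemma~\ref{lem:clocks}(a), each of the two products, followed by
$\Gamma^{(i)}_{t_i+1}\Gamma^{(j)}_{t_j+1}$, takes $\Theta(\bt)$ to within
$2\eta$ of $\Theta(\bt+\be_i+\be_j)$. Thus
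\begin{equation}
\label{eq:commutator}
\|D_{ij}(\bt)\,\Theta(\bt)\|\le4\eta.
\end{equation}

Let $s$ and $s'$ be equivalent schedules of length $q\ge2$, with last edges
$e$ and $f$. If $e=f$, then $\|\Psi_s-\Psi_{s'}\|\le\lambda_{q-1}$. Otherwise,
choose a schedule $s_0$ of length $q-2$ such that $s_0ef$ is equivalent to
both. Then $\Psi_s$ is within $\lambda_{q-1}$ of $\Psi_{s_0fe}$, and
$\Psi_{s'}$ is within $\lambda_{q-1}$ of $\Psi_{s_0ef}$.

If $e$ and $f$ are disjoint, these last two vectors are equal. Suppose instead
that $e$ and $f$ meet at a vertex $v$, at its ports $i$ and $j$. Both orders
apply the same unitaries at the other two endpoints, and the same two swaps.
All of these can be moved after the two unitaries at $v$. Therefore, with
$\bt_v$ taken at the end of $s_0$,
\[
\|\Psi_{s_0ef}-\Psi_{s_0fe}\|=\|D_{ij}(\bt_v)\,\Psi_{s_0}\|
\le4\eta+2(\lambda_{q-2}+kr\eta),
\]
where we used (\ref{eq:transfer}), (\ref{eq:marginal}) and
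(\ref{eq:commutator}). Since $kr\ge2$, we conclude that
$\lambda_q\le4\lambda_{q-1}+4kr\eta$. It follows that
$\lambda_q+\frac43kr\eta\le\frac43kr\eta\,4^q$. Every schedule has length at
most $hkr/2$, so for all schedules we have
\begin{equation}
\label{eq:gamma}
\dist\bigl((\Psi_s)_{P_v},\,\mu(\bt_v)\bigr)\le\gamma,
\qquad\mbox{where }\gamma=2kr\,2^{hkr}\eta.
\end{equation}

\paragraph{Stage 3:}
Fix an order of the edges of the clique. Let $\Psi^t$ be the vector obtained
by advancing all edges in this order, $t$ times over. Let $\Phi^t$ be the
state of the algorithm on $T^*$ after $t$ rounds, with the part at $v$ held in
$P_v$. Then $\Phi^0=\Psi^0$.

To get $\Phi^{t+1}$ from $\Phi^t$, we apply $W_{t+1}$ at every vertex and then
swap on every edge of the clique. To get $\Psi^{t+1}$ from $\Psi^t$, we apply
a unitary $\Pi_v$ at every vertex $v$ and then make the same swaps. Here
$\Pi_v$ is the product of the $k$ unitaries $V_i$ along some monotone path
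from $t\bone$ to $(t+1)\bone$. The swaps can be postponed in this way because
a port register is not used again in the same sweep.

Let $\Gamma=\Gamma^{(1)}_{t+1}\cdots\Gamma^{(k)}_{t+1}$. By
Lemma~\ref{lem:clocks}(b), $\Gamma W_{t+1}\Theta(t\bone)=\Theta((t+1)\bone)$.
By Lemma~\ref{lem:clocks}(a), $\Gamma\,\Pi_v\Theta(t\bone)$ is within $k\eta$
of this vector. So $\|(W_{t+1}-\Pi_v)\Theta(t\bone)\|\le k\eta$. With
$W_{t+1}$ acting on $P_v$, (\ref{eq:transfer}) and (\ref{eq:gamma}) give
\[
\|(W_{t+1}-\Pi_v)\Psi^t\|\le k\eta+2\gamma\le3\gamma.
\]
Unitaries at different vertices commute, so we may replace $\Pi_v$ by
$W_{t+1}$ one vertex at a time. This yields
$\|\Phi^{t+1}-\Psi^{t+1}\|\le\|\Phi^t-\Psi^t\|+3h\gamma$. Using
(\ref{eq:gamma}) once more,
\[
\dist\bigl((\Phi^r)_{P_v},\,\mu(r\bone)\bigr)
\le3hr\gamma+\gamma\le4hr\gamma=\epsilon.
\]
By Lemma~\ref{lem:clocks}(b), $\mu(r\bone)$ is the state of the part in $T$
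after $r$ rounds.
\end{proof}

\section{Lower bounds for triangle detection}
\label{sec:triangle}
It remains to pass from $T$ and $T^*$ to legal inputs with exactly $n$
vertices, and to allow for the fact that any vertex may reject. Result~1 is
the case $h=3$ of the following theorem.

\begin{theorem}
\label{thm:main}
Fix $h\ge3$. Suppose a quantum algorithm with $r_0\ge1$ rounds and bandwidth
$B$ has the following behaviour on $n$-vertex networks. On every tree, all
vertices accept with probability at least $2/3$. On every network obtained
from a tree by completing a path on $h$ vertices to a clique, some vertex
rejects with probability at least $2/3$. Then
\[
\log n=O\bigl(r_0\log(2r_0)\,(r_0+\log(B+\log n))\bigr).
\]
In particular, $r_0=\Omega(\sqrt{\log n/\log\log n}\,)$ if
$B\le2^{\sqrt{\log n/\log\log n}}$, and $B\ge n^{\Omega(1/(r_0\log2r_0))}$ for
fixed $r_0$ and large $n$.
\end{theorem}
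\begin{proof}
Let $r=r_0+1$ and $\beta=\max\{B,\lceil\log N\rceil\}$, as in
Section~\ref{subsec:normal}. Put $\epsilon=1/(20h)$. Let $c_2$ be the constant
of Lemma~\ref{lem:hide}, and let $\Delta\ge h$ be the least integer that is at
least $(2^r\beta)^{c_2\log2r}$. The tree $T$ has at most $2\Delta^{2r+1}$
vertices. We show that
\begin{equation}
\label{eq:size}
122\,h\,\Delta^{2r+1}>\sqrt n/3.
\end{equation}
Taking logarithms then gives the main bound.

Suppose (\ref{eq:size}) fails. Take $T^*$ and $60h$ copies of $T$, and connect
them in a chain by adding edges between leaves. Call this graph the
{\em core}. It has at most $\sqrt n/3$ vertices. Attach a path to one of its
leaves so that there are $n$ vertices in all, and call the result $H_1$. Let
$H_0$ be obtained from $H_1$ by deleting all edges of the clique except those
of a spanning path. Then $H_0$ is a tree, and the algorithm must distinguish
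it from $H_1$.

In both networks, give the vertices of the core independent uniform
identifiers, and give the attached path the smallest unused ones. Number all
ports at random. Let $p_b$ be the probability that some vertex of $H_b$
rejects. Two identifiers coincide with probability less than $1/10$, so
\[
p_1-p_0\ge\frac9{10}\cdot\frac13-\frac1{10}=\frac15.
\]
Fix a value of the shared random string for which this inequality still holds.

Let $\pi$ be the probability that, on $T$, some vertex within distance $r$ of
the centre rejects. Call a vertex of $H_b$ {\em near} if it is within distance
$r$ of the $h$ vertices of the clique, and {\em far} otherwise. By
Fact~\ref{fact:cone}, the probability $q$ that some far vertex rejects is the
same in $H_0$ and $H_1$. In particular $p_0\ge q$.

All added edges are attached at distance $2r+1$ from the centres. So by
Fact~\ref{fact:cone}, the near vertices of $H_1$ behave as they do in $T^*$.
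Whether some near vertex of a given part rejects is decided by a measurement
on that part. By Lemma~\ref{lem:hide}, this happens with probability at most
$\pi+\epsilon$. Thus $p_1\le q+h(\pi+\epsilon)$.

In each copy of $T$, the vertices within distance $r$ of the centre are far.
By Fact~\ref{fact:cone}, one of them rejects with probability $\pi$,
independently across the copies. Thus $1-q\le e^{-60h\pi}$. Combining the two
estimates,
\[
p_1-p_0\le\min\{h(\pi+\epsilon),\;e^{-60h\pi}\}.
\]
If $\pi\le\epsilon$, the first term is at most $1/10$. Otherwise the second is
at most $e^{-3}$. Either way $p_1-p_0<1/5$, a contradiction. This proves
(\ref{eq:size}).

For the first special case, put $R=\sqrt{\log n/\log\log n}$ and assume
$r_0\le R$. The main bound becomes $\log n=O(r_0R\log\log n)$, so
$r_0=\Omega(R)$. The second special case follows by solving the main bound for
$B$.
\end{proof}

\section{Other subgraphs}
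\label{sec:other}
The same pair of networks works for every subgraph with a cycle.

\begin{theorem}
Let $H$ be a fixed connected graph and let $B=\Theta(\log n)$. If $H$ is a
tree, it can be detected in $O(1)$ rounds. Otherwise every quantum algorithm
detecting $H$ needs $\Omega(\sqrt{\log n/\log\log n}\,)$ rounds.
\end{theorem}
\begin{proof}
Korhonen and Rybicki~\cite{KR} detect any tree on $h$ vertices in $O(h2^h)$
deterministic classical rounds. Suppose $H$ has $h$ vertices and contains a
cycle. No tree contains $H$, and every network with a clique on $h$ vertices
does. So an algorithm detecting $H$ satisfies the hypothesis of
Theorem~\ref{thm:main}.
\end{proof}

\section{Conclusion and open problems}
\label{sec:conclusion}
We have shown that quantum networks need $(\log n)^{1/2-o(1)}$ rounds to
detect a triangle, or any other fixed subgraph with a cycle. The proof carries
information-theoretic round elimination over to a setting with many parties,
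in which the inputs being averaged over are themselves entangled quantum
systems.

The exact complexity remains open, even on planar networks. Our argument loses
in two places. Stage~2 of Lemma~\ref{lem:hide} multiplies the error by
$2^{O(r)}$, and Lemma~\ref{lem:glue} puts a factor $\log r$ in the exponent of
the degree. If both losses could be made polynomial, the same instances would
give $\Omega(\log n/\log\log n)$ rounds. We do not know whether the first loss
can be avoided, or whether a quantum algorithm can exploit it.

Our proof also assumes, as the standard model does, that the vertices start
without entanglement. We use this to bound the dimension of a branch and to
treat the parts as separate systems. We leave open whether the lower bound
survives arbitrary prior entanglement.

\appendix
\section{The conditional average encoding theorem}
We prove Fact~\ref{fact:avg}. The argument is the chain rule step
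of~\cite{SV}, with Fact~\ref{fact:FR} in place of the average encoding
theorem.

\medskip
\begin{proof}
By the chain rule,
\[
\sum_{j=1}^J I(X:Y_j\mid Y_1\cdots Y_{j-1})=I(X:Y_1\cdots Y_J)
\le2\log\dim X\le2\ell.
\]
So for some $j$, writing $P=Y_1\cdots Y_{j-1}$, we have
$I(X:Y_j\mid P)\le2\ell/J$. By symmetry, $I(X:Y_J\mid P)\le2\ell/J$ as well.
Fact~\ref{fact:FR} gives a channel $\mathcal R$ from $P$ to $XP$ with
\[
\dist\bigl(\rho_{XPY_J},\,\mathcal R(\rho_{PY_J})\bigr)^2
\le2\,(1-2^{-\ell/J})\le2\ell/J.
\]
Let $\cN$ discard $Y_j,\ldots,Y_{J-1}$, apply $\mathcal R$, and discard $P$.
Discarding registers does not increase the Bures distance, so $\cN$ has the
required property.
\end{proof}

\end{document}
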